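# Quasi-isometric rigidity of nilpotent groups of conformal type, and the bi-Lipschitz classification of their lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burago recently found an eight-dimensional nilpotent Lie group in which no lattice is bi-Lipschitz equivalent to a proper finite-index subgroup. For a large class of nilpotent Lie groups, containing his, we prove that every quasi-isometry from a nilpotent Lie group is asymptotic to an isomorphism. This proves the quasi-isometric classification conjecture for the class and classifies its lattices up to bi-Lipschitz equivalence. Covolume is a complete invariant for suitable groups of every dimension at least 7, and of every nilpotency class at least 3. Both bounds are optimal. One seven-dimensional group contains infinitely many lattices that remain pairwise inequivalent after passing to arbitrary finite-index subgroups.

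## 1. Introduction

Nilpotent Lie groups are assumed connected and simply connected, and carry left-invariant Riemannian metrics. Lattices carry word metrics.

### Previous results

Dymarz [Dy] found the first finitely generated groups that are quasi-isometric but not bi-Lipschitz equivalent. Finitely presented examples are in [DPT]. The question for cocompact lattices in one Lie group [BK] was answered by Burago [Bu]. He gave one nilpotent group, of dimension 8 and class 5, in which no lattice is bi-Lipschitz equivalent to a proper finite-index subgroup. His proof combines [GK, MST] with a computer calculation in the cohomology ring of that group.

A well-known conjecture says that quasi-isometric nilpotent Lie groups are isomorphic. Known invariants include the associated Carnot group [P1, P2], the real cohomology ring [Sh, Sa, GK] and the Dehn function [LPT]. The preprint [Da] claims the conjecture, by claiming that integrable measure equivalence determines the Mal'cev completion. That claim conflicts with [DLT], where nilpotent groups with the same Carnot group are shown to be integrably measure equivalent. We therefore regard the conjecture as open. In any case, it says nothing about covolumes.

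### New results

Let $H$ be a nilpotent Lie group of class $s$, with lower central series $\mathfrak h=\mathfrak h^1\supset\mathfrak h^2\supset\cdots$. Let $\mathfrak n=\operatorname{gr}\mathfrak h=V_1\oplus\dots\oplus V_s$, with bracket $[\,,]_0$. The group $H$ is *Carnot* if $\mathfrak h\cong\mathfrak n$.

**Definition.** $H$ is of *conformal type* if $s\ge2$ and all graded automorphisms of $\mathfrak n$ act on $V_1$ by similarities of one inner product. A layer $V_j$ is *rigid* if $\dim_{\mathbb C}[V_1\otimes\mathbb C,v]_0\ge2$ for every nonzero $v\in V_j\otimes\mathbb C$. The group $H$ is *admissible* if it is of conformal type and, for some $k\ge2$, the ideal $\mathfrak h^k$ has class at most 2 and $V_j$ is rigid for $2\le j<k$.

Taking $k=2$ shows that **every group of conformal type that has class at most 5, or is metabelian, is admissible**. Also, $H$ is of conformal type as soon as some quotient $\mathfrak h/\mathfrak h^j$ is.

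**Theorem A.** *Let $H$ be admissible, $G$ any nilpotent Lie group, and $f:G\to H$ a quasi-isometry. There is a Lie group isomorphism $\varphi:G\to H$ such that*
$$\sup_{x\in G}d\big(f(x)^{-1}f(xg),\varphi(g)\big)=o\big(d(1,g)\big)\qquad(g\to\infty).$$

**Theorem B.** *Let $H$ be admissible. A lattice $\Gamma$ in a nilpotent Lie group $G$ is bi-Lipschitz equivalent to a lattice $\Lambda<H$ if and only if some isomorphism $\varphi:G\to H$ satisfies $\operatorname{covol}\varphi(\Gamma)=\operatorname{covol}\Lambda$. If $H$ is Carnot, all its lattices are bi-Lipschitz equivalent. Otherwise, two lattices of $H$ are bi-Lipschitz equivalent if and only if they have the same covolume.*

Burago's group is admissible and not Carnot by [Bu, Proposition 2.1], so Theorem B contains his theorem. Call a group *covolume-rigid* if it has lattices and covolume classifies them up to bi-Lipschitz equivalence.

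**Theorem C.**

1. *There are covolume-rigid nilpotent Lie groups of every dimension $n\ge7$. There are also such groups of every class $s\ge3$.*
2. *Both bounds are optimal. In a nilpotent Lie group of dimension at most 6, or of class at most 2, all lattices are bi-Lipschitz equivalent.*
3. *One nilpotent Lie group of dimension 7 contains lattices $\Gamma_p$, indexed by the primes, such that for $p\ne q$ no finite-index subgroup of $\Gamma_p$ is bi-Lipschitz equivalent to any finite-index subgroup of $\Gamma_q$.*

The proofs use no computer calculation. We do not settle the conjecture for non-admissible groups.

### Method

We first show that the blow-downs of $f$ converge at rate $R^{-\alpha}$ for every $\alpha<1$. We then view $f^{-1}df$ as a stationary flat connection. A singular integral estimate makes it constant modulo $\mathfrak h^k$ after a change of gauge. The remaining fluctuation lies in an ideal of class at most 2, where it can be averaged out.

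Several ingredients have known origins. Averaging over translates of $f$ follows [Sh, Sa, AY, MST]. Lemma 1 is a form of Tanaka's finiteness criterion [Ta]. Section 4 uses the compactness method of regularity theory, as in [AL]. Lemma 3 is a variant of results of Guichardet [Gui] and Shalom [Sh]. Transference from a free nilpotent group is used as in [ERS].

## 2. Notation and two standard facts

In Sections 2–6, $f:G\to H$ is as in Theorem A. By Pansu [P2], $\operatorname{gr}\mathfrak g\cong\mathfrak n$. Using exponential coordinates and complements in the lower central series, we identify $G$, $H$ and the Carnot group $N$ of $\mathfrak n$ with the vector space $\mathfrak n$. Write $y_j$ for the $V_j$-component of $y$, fix a Euclidean norm $\|\cdot\|$, and put
$$\delta_ty=\sum_jt^jy_j,\qquad |y|=\max_j\|y_j\|^{1/j},\qquad\langle y\rangle=1+|y|.$$
For $G$ and for $H$, the rescaled law $y*_ty'=\delta_t(\delta_{1/t}y\cdot\delta_{1/t}y')$ is polynomial in $(t,y,y')$. At $t=0$ it is the law of $N$. Put
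$$f_x(g)=f(x)^{-1}f(xg),\qquad F_{x,R}=\delta_{1/R}\circ f_x\circ\delta_R.$$

**(F1)** In $G$ and $H$, $\langle g\rangle$ is comparable to $1+d(1,g)$ [Guv]. Consequently, if $R_i\to\infty$, any sequence $F_{x_i,R_i}$ has a subsequence converging locally uniformly to a bi-Lipschitz homeomorphism of $N$ fixing $0$. Here $N$ has a Carnot–Carathéodory metric, and the bi-Lipschitz constant depends only on $f$.

**(F2)** Every bi-Lipschitz homeomorphism of $N$ fixing $0$ is a graded automorphism. Indeed, its Pansu differential is almost everywhere a graded automorphism [P2], hence a similarity. By Capogna–Cowling [CC], the map is smooth and conformal. By Cowling–Ottazzi [CO, Theorem 4.1], either it is affine, or $N$ is a rank-one Iwasawa group and the map is a Möbius transformation of $N\cup\{\infty\}$. In the second case it fixes $\infty$, so it is again affine.

Fix a basis $X_1,\dots,X_r$ of $V_1$. Lie algebra elements act as left-invariant vector fields, and $X^I$ denotes a word of length $|I|$ in the $X_i$. Put $\Delta=\sum_iX_i^2$.

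## 3. The linearized contact equation

For $p<q$ and a function $u=(u_p,\dots,u_q)$ with values in $V_p\oplus\dots\oplus V_q$, put
$$\mathcal C_ju=\big(X_iu_{j+1}+[X_i,u_j]_0\big)_{i\le r}\qquad(p\le j<q).$$

**Lemma 1.** *Suppose that $(p,q)=(1,s)$, or that $q=p+1$ and $V_p$ is rigid. On $N$, for all large $m$, each $X^Ju_p$ with $|J|=m$ is a fixed linear combination of the components of the $X^I\mathcal C_ju$ with $|I|=m+j-p$.*

*Proof.* Take the free left $U(\mathfrak n)$-module on the scalar components of $u$, and let $M$ be its quotient by the components of the $\mathcal C_ju$. Grade $M$ by $\deg X_i=1$ and $\deg u_j=-j$. It suffices to prove $\dim M<\infty$.

The quotient $M/\mathfrak n^2M$ is a finitely generated module over the polynomial ring $\operatorname{Sym}V_1$. Its fibre at $\xi\in V_1^*\otimes\mathbb C$ is dual to the space of complex solutions of
$$\xi(X)v_{j+1}+[X,v_j]_0=0\qquad(X\in V_1,\ p\le j<q).$$
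We show that $v=0$ when $\xi\neq0$. It is enough to show $v_p=0$. If $V_p$ is rigid, this is immediate.

Let $(p,q)=(1,s)$. The operators $\operatorname{ad}X$, $X\in V_1$, preserve the span of the $v_j$ and commute on it. So $[\mathfrak n^2,v_1]_0=0$. Extending $\xi$ by zero on $\mathfrak n^2$, we get $[Y,v_1]_0=-\xi(Y)v_2$ for all $Y$. Hence $D(Y)=\xi(Y)v_1$ is a complex graded derivation vanishing on $V_2$.

A graded automorphism of similarity ratio $\lambda$ is $\delta_\lambda$ times an element of a compact group. If it is the identity on $V_2$, then $\lambda=1$. So the real and imaginary parts of $D$ are skew-symmetric on $V_1$. A skew-symmetric complex matrix cannot have rank one, so $v_1=0$.

By the Nullstellensatz, $\dim M/\mathfrak n^2M<\infty$. Now descend from $\mathfrak n^2$ to $0$ through graded ideals $\mathfrak i+\mathbb RZ\supset\mathfrak i$, with $Z$ homogeneous and central modulo $\mathfrak i$. Put $M'=M/\mathfrak iM$ and suppose $\dim M'/ZM'<\infty$. By the graded Nakayama lemma, $M'$ is finitely generated over $\mathbb R[Z]$. So $M'/(Z-1)M'$ is a finite-dimensional representation of $\mathfrak n$ on which $Z\in[\mathfrak n,\mathfrak n]$ acts as the identity. Taking the trace shows that this representation is zero. Thus $M'$ has rank zero over $\mathbb R[Z]$, and $\dim M'<\infty$. ∎

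A homogeneous Lie relation of degree $m$ among the $X_i$ in $\mathfrak n$ holds in $\mathfrak g$ up to brackets of greater length. So homogeneous identities between words in $U(\mathfrak n)$ hold in $U(\mathfrak g)$ up to longer words. For a large integer $\ell$, Lemma 1 therefore gives an identity **on $G$**, with finitely many constant matrix coefficients:
$$\Delta^\ell u_p=\sum_j\sum_{|I|=2\ell+j-p}Q_{j,I}X^I\mathcal C_ju+\sum_j\sum_{|J|>2\ell+j-p}S_{j,J}X^Ju_j.\tag{1}$$

## 4. A rate of convergence for blow-downs

**Proposition 2.** *There is a graded automorphism $A$ of $\mathfrak n$ such that, for every $\alpha\in(0,1)$,*
$$\|F_{x,R}(y)-Ay\|\le C_\alpha R^{-\alpha}\qquad(x\in G,\ R\ge1,\ |y|\le1).$$

*Proof.* Let $e(x,R)$ be the minimum of $\sup_{|y|\le1}\|F_{x,R}(y)-Ay\|$ over all graded Lie algebra endomorphisms $A$. Let $A_{x,R}$ be a minimizer, and put $E(R)=\sup_xe(x,R)$. The function $E$ and the minimizers are bounded. By (F1) and (F2), $E(R)\to0$, and for large $R$ the minimizers lie in a compact set of automorphisms.

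For every $K$ there are $K'$ and $C$ such that
$$\|A_{x,R}-A_{x',R'}\|\le C\big(E(R)+E(R')+E(K'R)\big)\tag{2}$$
whenever $R,R'\ge1$, $K^{-1}\le R'/R\le K$ and $|x^{-1}x'|\le KR$. To see this, enclose both balls in the ball of radius $K'R$ about $x$. On each of the three balls, $f(g)_1$ is approximated by an affine function of $g_1$, with error at most the radius times the corresponding $E$. Comparing these functions proves (2) on $V_1$. A graded endomorphism is a polynomial function of its restriction to $V_1$, so (2) follows.

It suffices to prove $E(R)=O(R^{-\alpha})$. Then (2), summed over dyadic scales, shows that $A_{x,R}$ converges at this rate to an automorphism independent of $x$.

*Choice of scales.* Suppose that $R^\alpha E(R)$ is unbounded. For $T\to\infty$, choose $R=R_T\geq1$ at which $E(R)\min(R,T)^\alpha$ is at least half its supremum. Put $\varepsilon=E(R)$. Then $R\to\infty$, $\varepsilon\to0$, $1/R=o(\varepsilon)$, and
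$$E(\rho R)\le2\varepsilon\max(1,\rho^{-\alpha})\qquad(\rho\ge1/R).\tag{3}$$
Choose $x$ with $e(x,R)\ge\varepsilon/2$. Write $F=F_{x,R}$, $A=A_{x,R}$ and $A^{y,\rho}=A_{x\delta_Ry,\,\rho R}$. By (2) and (3), for $y$ in a fixed compact set,
$$\|A^{y,\rho}-A\|\le C\varepsilon\rho^{-\alpha}\quad(1/R\le\rho\le1),\qquad\|A^{0,\rho}-A\|\le C\varepsilon\log(2\rho)\quad(\rho\ge1).\tag{4}$$

*Linearization.* In the rest of this proof, unmarked products and $\operatorname{Ad}$ refer to $N$. Define $u=u^T$ by $A^{-1}F(y)=y\cdot(\varepsilon u(y))$. By (3) and (4), these functions are locally uniformly bounded, $u(0)=0$, and
$$\|u_1(y)\|\le C\langle y\rangle\log(2\langle y\rangle).\tag{5}$$
For a graded derivation $D$, put $v_D(h)=\frac d{d\tau}\big|_0\,h^{-1}\cdot e^{\tau D}h$. This map commutes with dilations. With $\nabla_Y=Y+[Y,\cdot\,]_0$, it satisfies $\nabla_Yv_D=DY$.

Fix $\rho\le1$. By (4), $A^{-1}A^{y,\rho}=e^{\varepsilon D}$ for a graded derivation with $\|D\|\le C\rho^{-\alpha}$. Let $|h|\le\rho$ and $y'=y*^G_{1/R}h$. The rescaled laws differ from that of $N$ by $O(1/R)=o(\varepsilon)$ on compact sets. Therefore
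$$A^{-1}\big(F(y)^{-1}*^H_{1/R}F(y')\big)=h\cdot\big(\varepsilon(u(y')-\operatorname{Ad}_h^{-1}u(y))\big)+o(\varepsilon),$$
$$A^{-1}A^{y,\rho}h=h\cdot(\varepsilon v_D(h))+o(\varepsilon).$$
The definition of $A^{y,\rho}$ and (3) now give
$$\big\|\delta_{1/\rho}\big(u(y')-\operatorname{Ad}_h^{-1}u(y)-v_D(h)\big)\big\|\le C\rho^{-\alpha}+o(1).\tag{6}$$
Here $C$ is independent of $\rho$, and for fixed $\rho$ the term $o(1)$ is uniform in $h$ and in $y$ in a compact set.

In particular, $\|u(y')-u(y)\|\le C\rho^{1-\alpha}+o(1)$. So a subsequence converges locally uniformly to a continuous function, again called $u$. It satisfies (5). For each $y$ and $\rho$, it also satisfies (6) for some $D$, with $y'=yh$ and without the $o(1)$.

*The limit.* The functions $h\mapsto\operatorname{Ad}_h^{-1}c+v_D(h)$ are killed by all $\mathcal C_j$. Pair $\mathcal C_j(u(y\,\cdot))$ with a smooth approximate identity at scale $\rho$. By (6) and one integration by parts, the result is $O(\rho^{j-\alpha})$, locally uniformly in $y$. Letting $\rho\to0$ gives $\mathcal C_ju=0$ in distributions for $1\le j<s$.

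By Lemma 1, all sufficiently long words kill $u_1$, so $u_1$ is a polynomial. By (5), its weighted degree is at most 1.

Define $DY=\nabla_Yu$. For $X\in V_1$, $DX=Xu_1$ is a constant in $V_1$. We also have $D[Y,Y']_0=\nabla_YDY'-\nabla_{Y'}DY$. By induction on the layers, $D$ is a constant graded derivation. The function $u-v_D$ is $\nabla$-parallel and vanishes at $0$, so $u=v_D$.

Hence $F=Ae^{\varepsilon D}+o(\varepsilon)$ on $\{|y|\le1\}$. This contradicts $e(x,R)\ge\varepsilon/2$. ∎

From now on we change the identification of $\mathfrak g$ with $\mathfrak n$ so that $A=\mathrm{id}$.

## 5. Stationary forms

### The connection

We first smooth $f$. A compactly supported probability measure $\nu$ on $H$ has a unique barycentre $c$ with $\int\log(c^{-1}y)\,d\nu(y)=0$. Solving layer by layer shows that $c$ is a polynomial in finitely many moments of $\nu$. It is equivariant under left translations.

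After a bounded change, $f$ is Borel. Replace $f(x)$ by the barycentre of $f_*(\chi(x^{-1}y)\,dy)$, where $\chi$ is a smooth compactly supported probability density. This moves $f$ a bounded distance, so Proposition 2 still holds. All derivatives of $f_x$ are now bounded on compact sets, uniformly in $x$.

Let $\Omega$ be the closure of $\{f_x\}$ in $C^\infty_{\rm loc}(G,H)$. It is compact. We denote its points by $x$ and the corresponding maps by $f_x$. The group $G$ acts on the right, with
$$f_x(gh)=f_x(g)\,f_{xg}(h).\tag{7}$$
Proposition 2 holds for all $x\in\Omega$. Since $G$ is amenable, there is an ergodic invariant probability measure on $\Omega$. Write $\mathbb E$ for its expectation.

Let $\mathcal A$ be the algebra of functions that are smooth vectors in $L^p(\Omega)$ for all $p<\infty$. A *stationary form* is an element of $\Lambda^*\mathfrak g^*\otimes\mathcal A$, possibly vector-valued. It restricts to a smooth form on $G$ along almost every orbit, and the Chevalley–Eilenberg differential $d$ restricts to the exterior derivative. The operators $d$ and $\mathbb E$ commute. A form $a$ is *constant* if $a=\mathbb Ea$.

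The forms $f_x^{-1}df_x$ define a stationary $\mathfrak h$-valued 1-form $\omega$. It is *flat*:
$$d\omega+\tfrac12[\omega,\omega]=0.$$
The homomorphism $g\mapsto\mathbb Ef_x(g)_1-g_1$ is sublinear by Proposition 2, so it is zero. Thus $\mathbb E\omega_1$ is the projection $\theta:\mathfrak g\to V_1$.

For $u\in\mathcal A\otimes V_j$, the gauge transform $\operatorname{Ad}(e^u)\omega+e^ud(e^{-u})$ is again stationary and flat, since the formula is polynomial. It equals $\omega-du$ modulo $\mathfrak h^{j+1}$.

**Lemma 3.** *Let $M$ be a finite-dimensional $\mathfrak g$-module on which $\mathfrak g$ acts nilpotently. Let $a$ be a stationary $M$-valued 1-form that is closed for the twisted differential $d_M$ and has $\mathbb Ea=0$. Then $a=\lim d_Mv_n$ in $L^2$, for smooth vectors $v_n\in L^2(\Omega)\otimes M$.*

*Proof.* We may complexify. Take a complete flag $0=\mathfrak z_0\subset\mathfrak z_1\subset\dots\subset\mathfrak g$ with $[\mathfrak g,\mathfrak z_i]\subset\mathfrak z_{i-1}$. Let $\mathcal H_i$ consist of the $\mathfrak z_{i-1}$-invariant functions orthogonal to the $\mathfrak z_i$-invariant ones. These spaces are $G$-invariant. By ergodicity their sum is the space of mean-zero functions. So we may assume that $a$ has coefficients in one $\mathcal H_i$.

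Choose $Z\in\mathfrak z_i\setminus\mathfrak z_{i-1}$. It acts on $\mathcal H_i$ by an injective skew-adjoint operator $T$ commuting with $G$. It acts on $\Lambda^*\mathfrak g^*\otimes M$ by an operator $S$ with $S^m=0$ for some $m$. Cartan's formula reads $T+S=d_M\iota_Z+\iota_Zd_M$, and $T$, $S$, $d_M$ commute. Since $T+S$ divides $T^m-(-S)^m=T^m$, the operator $T^m$ sends closed forms to exact forms.

Therefore $\chi(\sqrt{-1}\,T)a$ is exact for each $\chi\in C_c^\infty(\mathbb R\setminus\{0\})$. These forms converge to $a$ as $\chi\uparrow1$. ∎

### Heat kernel estimates

Let $\widetilde G$ be the free nilpotent Lie group of class $s$ on $X_1,\dots,X_r$. It acts on $G$ and on $\Omega$ through the quotient map $\widetilde G\to G$. Let $P_t=e^{t\Delta}$ be averaging against its heat kernel. We use two standard facts.

**(H1)** The heat kernel of $\widetilde G$ is a Schwartz function and is homogeneous under dilations [FS, Chapter 1]. So the kernels of $P_1X^JP_\sigma X^I$, $0\le\sigma\le1$, form a bounded set of Schwartz functions. Rescaling gives, for $t\ge1$, $0\le\sigma\le t$ and $b,m\ge0$,
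$$|u(h)|\le(b+\langle h\rangle)^m\ \text{ on }G\quad\Longrightarrow\quad|(P_tX^JP_\sigma X^Iu)(1)|\le Ct^{-(|I|+|J|)/2}(b+\sqrt t)^m.$$
Likewise $\|P_{t-\sigma}-P_t\|_{L^\infty\to L^\infty}\le C\sigma/t$. On nonsmooth functions these operators are defined by their kernels.

**(H2)** For $|J|=2\ell>0$ and $1<p<\infty$, the operators $\int_1^Tt^{\ell-1}P_tX^J\,dt$ are bounded on $L^p(\Omega)$, uniformly in $T$. On $\widetilde G$, their kernels are $\int_1^T\psi_{\sqrt t}\,dt/t$, where $\psi_\rho$ are the $L^1$-normalized dilates of a Schwartz function of integral zero. The bound on $L^p(\widetilde G)$ is thus the Calderón–Zygmund theorem for homogeneous groups [St, Chapter XIII]. It passes to $\Omega$ by transference for amenable groups [CW].

**Lemma 4.** *Let $a$ be a closed real stationary 1-form and put $b=\sum_iX_ia(X_i)$. Suppose there are $\ell\geq1$, $\gamma>0$ and $c_J\in\bigcap_{p<\infty}L^p(\Omega)$ such that*
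$$\Big\|t^\ell P_t\Delta^{\ell-1}b-\sum_{|J|=2\ell}t^\ell P_tX^Jc_J\Big\|_\infty\le Ct^{-\gamma}\qquad(t\ge1).$$
*Then $a=\mathbb Ea+du$ for some $u\in\mathcal A$.*

*Proof.* By the hypothesis and (H2), the functions
$$u_T=\frac{(-1)^\ell}{(\ell-1)!}\int_0^Tt^{\ell-1}P_t\Delta^{\ell-1}b\,dt$$
are bounded in each $L^p$, $1<p<\infty$. By ergodicity the kernel of $\Delta$ consists of the constants, and $\mathbb Eb=0$. So the spectral theorem gives $\Delta u_T\to b$ in $L^2$.

A weak limit $u$ of the $u_T$ lies in all these $L^p$ and satisfies $\Delta u=b$. The formula $u=P_1u-\int_0^1P_tb\,dt$ shows that $u\in\mathcal A$.

The form $a'=a-\mathbb Ea-du$ is closed, has mean zero, and satisfies $\sum_iX_ia'(X_i)=0$. By Lemma 3, $a'=\lim dv_n$. Hence
$$\sum_i\mathbb E\,a'(X_i)^2=\lim_n\sum_i\mathbb E\,\big(a'(X_i)\,X_iv_n\big)=0.$$
A closed 1-form that vanishes on the generators $X_i$ is zero. ∎

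## 6. Proof of Theorem A

### Step 1: the first layer

We show that Lemma 4 applies to each component of $\omega_1$. Put
$$\eta=\frac1{4s},\qquad\alpha=1-\eta,\qquad\kappa=\frac12-\eta.$$
In this step, products, brackets and $\operatorname{Ad}$ refer to $G$. Define $w^x$ by $f_x(g)=g\cdot w^x(g)$, and put $W^x(g)=w^x(g)-\mathbb Ew^x(g)$. By Proposition 2,
$$W^x_j(g)=O(\langle g\rangle^{j-1+\eta}).\tag{8}$$
We claim that $W$ is an approximate cocycle:
$$\big(W^x(gh)-\operatorname{Ad}_h^{-1}W^x(g)-W^{xg}(h)\big)_j=\begin{cases}0&j=1,\\O\big((\langle g\rangle+\langle h\rangle)^{j-2+2\eta}\big)&j\ge2.\end{cases}\tag{9}$$

The case $j=1$ is immediate from (7). For the rest, put $R=\langle g\rangle+\langle h\rangle$ and $t=1/R$, and apply $\delta_t$ to all terms in (7). The rescaled values of $w$ are $O(R^{-\alpha})$. We have $y*^H_ty'=y*^G_ty'*^G_t\big(tB(t,y,y')\big)$ for a polynomial $B$. So in rescaled coordinates (7) becomes
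$$w^x(gh)=\operatorname{Ad}_h^{-1}w^x(g)+w^{xg}(h)+tB(t,g,h)+O(R^{-2\alpha}).$$
The term $tB(t,g,h)$, which records the difference between $G$ and $H$, does not depend on $x$. Subtracting the mean removes it, and undoing the rescaling proves (9).

Define a left-invariant operator on $G$ by
$$\mathcal Bu=\big(X^I(X_iu+[X_i,u])_{j+1}\big)_{i\le r,\ 1\le j<s,\ |I|=j-1}.$$
It kills the functions $h\mapsto\operatorname{Ad}_h^{-1}c$, and it applies only words of length at least $j-1$ to $u_j$. Using $[\,,]$ instead of $[\,,]_0$ in (1) changes only the last sum. So
$$\Delta^\ell u_1=\sum_{|J|=2\ell}Q_JX^J\mathcal Bu+\sum_j\sum_{|J|\ge2\ell+j}S_{j,J}X^Ju_j.\tag{10}$$

For $\tau\ge1$ put $\Phi_\tau(x)=(P_\tau\mathcal BW^x)(1)$. By (8) and (H1), $\Phi_1$ is bounded. Applying $P_\tau\mathcal B$ to (9) in the variable $h$ gives
$$(P_\tau\mathcal BW^x)(g)=\Phi_\tau(xg)+O\big(\tau^{-\kappa}(1+\langle g\rangle/\sqrt\tau)^s\big).\tag{11}$$
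Applying $P_\tau$ once more gives $\Phi_{2\tau}=P_\tau\Phi_\tau+e_\tau$ with $\|e_\tau\|_\infty\le C\tau^{-\kappa}$.

Let $\sigma$ and $\tau$ range over $1,2,4,\dots$. The function $\Phi=\Phi_1+\sum_\sigma e_\sigma$ is bounded. Since $\Phi_\tau=P_{\tau-1}\Phi_1+\sum_{\sigma<\tau}P_{\tau-2\sigma}e_\sigma$, we get
$$\|\Phi_\tau-P_\tau\Phi\|_\infty\le C\Big(\frac1\tau+\sum_{\sigma<\tau}\frac{\sigma^{1-\kappa}}\tau+\sum_{\sigma\ge\tau}\sigma^{-\kappa}\Big)\le C\tau^{-\kappa}.\tag{12}$$

Given $t\ge1$, choose such a $\tau$ with $t^{1-\eta}/2<\tau\le t^{1-\eta}$. For $|J|=2\ell$, uniformly in $x$,
$$\begin{aligned}
t^\ell(P_tX^J\mathcal BW^x)(1)&=t^\ell(P_tX^JP_\tau\mathcal BW^x)(1)+O(\tau t^{-1+\eta/2}),\\
t^\ell(P_tX^JP_\tau\mathcal BW^x)(1)&=t^\ell P_tX^J\Phi_\tau(x)+O\big(\tau^{-\kappa}(t/\tau)^{s/2}\big),\\
t^\ell P_tX^J\Phi_\tau(x)&=t^\ell P_tX^J\Phi(x)+O(\tau^{-\kappa}+\tau/t).
\end{aligned}$$
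These follow from (H1) together with (8), (11) and (12) respectively. The first and third also use $P_\tau-1=\int_0^\tau\Delta P_\lambda\,d\lambda$.

All the errors are $O(t^{-\gamma})$ for some $\gamma>0$. Indeed, $\tau t^{-1+\eta/2}\le t^{-\eta/2}$, and $\kappa(1-\eta)\ge21/64>1/8=\eta s/2$.

Now apply $t^\ell P_t$ to (10) with $u=W^x$, and evaluate at the identity. The last sum contributes $O(t^{(\eta-1)/2})$ by (8) and (H1). The left side is $t^\ell P_t\Delta^{\ell-1}b(x)$, where $b=\sum_iX_i\omega_1(X_i)$. So Lemma 4 applies with $c_J=Q_J\Phi$, and $\omega_1=\theta+du$ for some $u\in\mathcal A\otimes V_1$.

After a gauge transformation, we may therefore assume that $\omega_1=\theta$.

### Step 2: the rigid layers

Suppose that $2\le j<k$ and that $\omega$ is constant modulo $\mathfrak h^j$. Put $L=\mathbb E\omega$ and $a=\omega-L$. Subtracting from the flatness equation its mean gives
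$$da+[L,a]+\tfrac12\big([a,a]-\mathbb E[a,a]\big)=0.\tag{13}$$
Since $2j\ge j+2$, the components in $V_j$ and $V_{j+1}$ are
$$da_j=0,\qquad da_{j+1}+[\theta,a_j]_0=0.$$
Along almost every orbit we can thus find functions $u_j,u_{j+1}$ on $G$ with $a_j=du_j$ and $a_{j+1}=du_{j+1}+[\theta,u_j]_0$. The quantities
$$\mathcal C_ju=(a_{j+1}(X_i))_i,\qquad X_iu_j=a_j(X_i),\qquad X_lX_iu_{j+1}=X_la_{j+1}(X_i)-[X_i,a_j(X_l)]_0$$
are all restrictions of elements of $\mathcal A$. Since $V_j$ is rigid, (1) holds with $(p,q)=(j,j+1)$. It gives
$$\Delta^{\ell-1}\sum_iX_ia_j(X_i)=\sum_{|J|=2\ell}X^Jc_J,\qquad c_J\in\mathcal A\otimes V_j.$$
By Lemma 4, $a_j$ has a primitive in $\mathcal A\otimes V_j$. A gauge transformation makes $\omega$ constant modulo $\mathfrak h^{j+1}$.

By induction, we may assume that $\omega$ is constant modulo $\mathfrak a=\mathfrak h^k$, with $\omega_1=\theta$.

### Step 3: averaging

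Put $\mathfrak b=[\mathfrak a,\mathfrak a]$, so that $[\mathfrak a,\mathfrak b]=0$. Again write $\omega=L+a$ with $L=\mathbb E\omega$. The mean of the flatness equation is
$$dL+\tfrac12[L,L]=-\tfrac12\mathbb E[a,a],\tag{14}$$
and the right side takes values in $\mathfrak b$. Hence $\operatorname{ad}\circ L$ makes $\mathfrak a/\mathfrak b$ and $\mathfrak b$ into nilpotent $\mathfrak g$-modules, with differential $d_L=d+[L,\cdot\,]$. The bracket $\mathfrak a/\mathfrak b\times\mathfrak a/\mathfrak b\to\mathfrak b$ is well defined and equivariant.

By (13), the image $\bar a$ of $a$ in $\mathfrak a/\mathfrak b$ is $d_L$-closed. Lemma 3 gives $\bar a=\lim d_Lv_n$. Therefore
$$\mathbb E[a,a]=\lim_n\mathbb E[d_Lv_n,\bar a]=\lim_nd_L\,\mathbb E[v_n,\bar a].$$
The space $d_L(\mathfrak g^*\otimes\mathfrak b)$ is finite-dimensional, hence closed. So $\frac12\mathbb E[a,a]=d_Lc$ for a linear map $c:\mathfrak g\to\mathfrak b$.

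Put $\varphi=L+c$. Since $[c,c]=0$, equation (14) gives $d\varphi+\frac12[\varphi,\varphi]=0$. That is, $\varphi:\mathfrak g\to\mathfrak h$ is a Lie algebra homomorphism. Its first layer is $\theta$, so $\operatorname{gr}\varphi=\mathrm{id}$ and $\varphi$ is an isomorphism.

Finally, let $R=\langle g\rangle$. Then $\delta_{1/R}\varphi(g)=\delta_{1/R}g+O(1/R)$. By Proposition 2, $\delta_{1/R}\big(\varphi(g)^{-1}f_x(g)\big)=O(R^{-\alpha})$, with the product taken in $H$. By (F1), $d(f_x(g),\varphi(g))=O(R^{1-\alpha/s})$ uniformly in $x$. This proves Theorem A. ∎

## 7. Proof of Theorem B

Lattices of equal covolume in a nilpotent Lie group are bi-Lipschitz equivalent, by a standard argument mentioned in [Bu]. Tile the group by translates of a bounded fundamental domain for each lattice. The bipartite graph of overlapping tiles is locally finite, and it satisfies Hall's condition on both sides because all tiles have the same volume. A perfect matching is a bijection of bounded displacement, hence bi-Lipschitz.

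Conversely, let $\beta:\Gamma\to\Lambda$ be a bi-Lipschitz bijection with $\beta(1)=1$. Extend it to a quasi-isometry $G\to H$, and identify $G$ with $H$ by the isomorphism of Theorem A. Then $d(1,\beta(\gamma))=(1+o(1))\,d(1,\gamma)$. By Pansu [P1], balls in $H$ have volume $(c+o(1))R^Q$ for some $c,Q>0$. So a lattice has $(c+o(1))R^Q/\operatorname{covol}$ points in the ball of radius $R$. Since $\beta$ is bijective, the covolumes agree.

If $H$ is Carnot, its dilations realize every ratio of covolumes. It remains to show that $H$ is Carnot whenever it has an automorphism $\varphi$ with $|\det\varphi|\ne1$. By conformal type, $\operatorname{gr}\varphi$ is $\delta_\lambda$ times an element of a compact group, with $\lambda\ne1$. So the eigenvalues of $\varphi$ on $\mathfrak h^j/\mathfrak h^{j+1}$ have modulus $\lambda^j$. Grouping the generalized eigenspaces by modulus gives a Lie algebra grading that splits the lower central series. Thus $H$ is Carnot. ∎

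## 8. Proof of Theorem C

Every nilpotent Lie algebra of class at most 2 has a positive grading. So does every one of dimension at most 6 [MS, Proposition 4.1]. The corresponding automorphisms realize all positive determinants, so the matching argument proves part 2.

For part 1, by Theorem B it suffices to give admissible algebras that are not Carnot and have rational structure constants. Rationality provides lattices, by Mal'cev's theorem. We use the following observation: if $\mathfrak h$ is Carnot, a basis of $V_1$ has lifts to $\mathfrak h$ that satisfy every relation it satisfies in $\mathfrak n$.

### Dimension 7

Take a basis $x_1,\dots,x_7$ with nonzero brackets
$$[x_1,x_2]=x_3,\quad[x_1,x_3]=x_4,\quad[x_2,x_3]=x_5,\quad[x_1,x_4]=x_6+x_7,$$
$$[x_2,x_5]=x_6,\quad[x_1,x_6]=x_7,\quad[x_3,x_5]=x_7.$$
This algebra is taken from the classification in dimension 7; see [Ma]. The weights of the basis vectors are $(1,1,2,3,3,4,5)$. The Jacobi identity needs checking only on $(x_1,x_2,x_j)$ for $j=3,4,5$. For $j=3,4$ all terms vanish, and for $j=5$ it reads $[x_1,x_6]=[x_3,x_5]$.

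In $\mathfrak n$, the layers $V_2$ and $V_4$ are lines. For $v=ax_1+bx_2$ we have $[v,[v,x_3]_0]_0=(a^2+b^2)x_6$. So graded automorphisms preserve $a^2+b^2$ up to a factor. The algebra is of conformal type and class 5, hence admissible.

The Lie polynomial
$$\mathsf r(y_1,y_2)=\big((\operatorname{ad}y_1)^2-(\operatorname{ad}y_2)^2\big)[y_1,y_2]$$
vanishes on $(x_1,x_2)$ in $\mathfrak n$. Let $y_i\equiv x_i\bmod\mathfrak h^2$ be any lifts. An inner automorphism removes their $x_3$-components, so we may assume $y_i\equiv x_i\bmod\mathfrak h^3$. Since $\mathfrak h^6=0$, we get $\mathsf r(y_1,y_2)=\mathsf r(x_1,x_2)=x_7\ne0$. So $\mathfrak h$ is not Carnot, and the group is covolume-rigid.

For a prime $p$, consider the basis
$$x_1,\ \sqrt p\,x_2,\ \sqrt p\,x_3,\ \sqrt p\,x_4,\ p\,x_5,\ \sqrt p\,x_6,\ \sqrt p\,x_7.$$
Its structure constants are those above, except that the brackets with indices $(2,5)$ and $(3,5)$ acquire a factor $p$. So it spans a rational form of $\mathfrak h$. Let $\Gamma_p$ be a lattice whose logarithms lie in this form.

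Normalize Haar measure by the basis $(x_i)$. The covolume of $\Gamma_p$ is the absolute determinant of a Mal'cev basis, so it lies in $p^{7/2}\mathbb Q=\sqrt p\,\mathbb Q$. The same holds for its finite-index subgroups. Since $\sqrt{p/q}$ is irrational for distinct primes, part 3 follows.

### Dimensions at least 8

For $m\ge3$, let $M$ be the quotient of $\mathbb R[a,b]$ by
$$I=(a^2+b^2-a^3)+(a,b)^{m+1}\qquad\text{or by}\qquad I+(a^{m-1}b).$$
In the first case $M$ has basis $a^i$ $(0\le i\le m)$ and $a^ib$ $(0\le i<m)$. In the second case $a^{m-1}b$ is omitted. Define $\mathfrak h=\mathbb Rx\oplus\mathbb Ry\oplus M$ by
$$[x,y]=1\in M,\qquad[x,\mu]=a\mu,\qquad[y,\mu]=b\mu\quad(\mu\in M),\qquad[M,M]=0.$$
This is a rational metabelian nilpotent Lie algebra of dimension $2m+3$ or $2m+2$. Every dimension $n\ge8$ occurs.

The kernel of the bracket map $\operatorname{Sym}^2V_1\to\operatorname{Hom}(V_2,V_4)$ is the line spanned by $x^2+y^2$. Graded automorphisms preserve this line. So $\mathfrak h$ is of conformal type, hence admissible.

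Any lifts $x',y'$ of $x,y$ act on $M$ as $a,b$, and $[x',y']$ is a unit of $M$. Therefore
$$\big((\operatorname{ad}x')^2+(\operatorname{ad}y')^2\big)[x',y']=a^3[x',y']\ne0.$$
This expression vanishes in $\mathfrak n$, so $\mathfrak h$ is not Carnot.

### Every class $s\ge3$

Let $\mathfrak m$ be the ideal $(a,b)$ of $\mathbb R[a,b]/(ab,\,a^s-b^s)$. Let $\mathfrak n=\mathbb R^3\otimes\mathfrak m$, with $[u\mu,v\nu]_0=(u\times v)\mu\nu$. This is a Carnot algebra of class $s$.

Let $e$ be a standard basis vector of $\mathbb R^3$. Define $\mathfrak h$ by changing only the brackets between $\mathbb R^3a$ and $\mathbb R^3b$:
$$[ua,vb]=(u\cdot v)\,e\,a^s.$$
The added term factors through the abelianization and takes values in the central subspace $V_s\subset\mathfrak n^3$. So the Jacobi identity holds and $\operatorname{gr}\mathfrak h=\mathfrak n$. The structure constants are rational.

*Conformal type.* The elements $v\in V_1$ with $\dim[V_1,v]_0\le2$ form the set $\mathbb R^3a\cup\mathbb R^3b$. So, up to the symmetry $a\leftrightarrow b$, a graded automorphism acts on these two subspaces by matrices $B$ and $B'$.

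For an orthonormal basis $u,v,w$ we have $u\times(v\times w)=0$. Since $a^3\neq0$, it follows that $Bu\times(Bv\times Bw)=0$, so $Bu\perp Bv$. Thus $B$ preserves orthogonality and is a similarity, and so is $B'$. If their ratios are $\lambda$ and $\lambda'$, the action on $V_s$ gives $\lambda^s=\lambda'^s$. Hence $\mathfrak h$ is of conformal type.

*Admissibility.* The cross product with a nonzero complex vector has rank 2, so $V_j$ is rigid for $2\le j\le s-2$. The ideal $\mathfrak h^{s-1}$ is abelian. So $\mathfrak h$ is admissible with $k=s-1$.

*Not Carnot.* If $\mathfrak h$ were Carnot, $ea$ and $eb$ would have commuting lifts. Write them as $P(a)+Q(b)$ and $\tilde P(a)+\tilde Q(b)$, with $\mathbb R^3$-valued polynomials
$$P=ea+O(a^2),\quad Q=O(b^2),\quad\tilde P=O(a^2),\quad\tilde Q=eb+O(b^2).$$
Their bracket is $P\times\tilde P+Q\times\tilde Q+ea^s$. Its vanishing forces
$$P\times\tilde P=wa^s+O(a^{s+1}),\qquad Q\times\tilde Q=w'b^s+O(b^{s+1}),\qquad w+w'+e=0.$$
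The coefficients of degree $s+1$ in the polynomial identities $P\cdot(P\times\tilde P)=0$ and $\tilde Q\cdot(Q\times\tilde Q)=0$ give $e\cdot w=e\cdot w'=0$. This contradicts $w+w'+e=0$, and completes the proof of Theorem C. ∎
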